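\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,geometry}
\usepackage{hyperref}

\title{The genus of curves on generic abelian varieties in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}

\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\CC{{\mathbb C}}
\def\FF{{\mathbb F}}
\def\PP{{\mathbf P}}
\def\Ac{{\mathcal A}}
\def\Cc{{\mathcal C}}
\def\Gc{{\mathcal G}}
\def\Oc{{\mathcal O}}
\def\ord{{\mathrm{ord}}}
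\def\Spec{{\mathrm{Spec}\,}}
\def\Frac{{\mathrm{Frac}}}
\def\Pic{{\mathrm{Pic}}}
\def\covgen{{\mathrm{cov.gen}}}

\begin{document}
\maketitle

\section*{Introduction}

The \textit{covering genus} of a variety $X$, written $\covgen(X)$, is the least geometric genus of a curve through a general point of $X$. On an abelian variety $A$ every curve can be translated through any point, so $\covgen(A)$ is the least genus of a smooth projective curve with a nonconstant map
$$
C\longrightarrow A.
$$
When $A$ is simple, it is also the least dimension of a Jacobian having $A$ as a quotient. The purpose of this paper is to prove that, in every characteristic, this measure of irrationality grows at least exponentially with the dimension of a generic abelian variety. We call a principally polarized abelian variety over an algebraically closed field \textit{generic} if its moduli point is the generic point of $\Ac_g$ over the prime field. Over an uncountable field, a very general one is generic.

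The problem has mostly been studied over $\CC$, by Hodge theory. Pirola (\cite{Pirola}) proved that a curve on a very general complex abelian variety of dimension $g\ge 4$ has genus greater than $g(g-1)/2$, and Bardelli, Ciliberto, and Verra (\cite{BCV}) studied the curves of least genus. The possibility of improving Pirola's bound exponentially comes up in recent work of Alvarado (\cite{Alvarado}). For the related invariants considered in \cite{BDELU,SU}, Voisin (\cite{Voisin}) showed that the covering gonality of a very general abelian variety is unbounded, and Martin (\cite{Martin}) gave a linear lower bound. Engel and Schreieder (\cite{ES}), building on their work with de Gaay Fortman (\cite{EGFS}), proved that the \textit{degree} of a curve on a very general complex principally polarized abelian variety is at least exponential in $g$. That result does not bound the genus, because an isogeny can raise the degree of a curve without raising its genus.

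In characteristic $p$ there is a further difficulty. The map from the curve may be inseparable, and so may its field of definition, so infinitesimal arguments lose information. Our argument is insensitive to this.

\begin{thmA}
Let $A$ be a generic principally polarized abelian variety of dimension $g$ over an algebraically closed field of any characteristic. If a smooth projective curve $C$ has a nonconstant map to $A$, then
$$
g(C)\ \ge\ 2^{(g-1)/2}.
$$
In characteristic $p>0$, the $p$-rank of $C$ is at least $2^{(g-1)/2}$.
\end{thmA}

The same bounds follow for every abelian variety isogenous to $A$. Complete intersections of divisors in $|3\Theta|$ show that $\log \covgen(A)=O(g\log g)$, so the exponent in Theorem A is correct up to a factor of order $\log g$.

Theorem A also says that $A$ is far from every variety of small degree, whatever the dimension of that variety.

\begin{thmB}
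Let $(A,\Theta)$ be as in Theorem A, and let $X\subset \PP^r$ be a variety with a nonconstant rational map to $A$. Then
$$
\deg(X)\ >\ 2^{(g+1)/4}.
$$
In particular this holds for every hypersurface birational to $A$, and every curve $C\subset A$ satisfies $3\,\Theta\cdot C>2^{(g+1)/4}$.
\end{thmB}

The last assertion extends the exponential growth found in \cite{ES} to positive characteristic, for effective curves and with a smaller base.

We deduce both theorems from one explicit example. Let $k$ be an algebraically closed field, and let $\Omega$ be an algebraic closure of the fraction field of
$$
R=k[[u_{ij}\mid 1\le i\le j\le g]].
$$
Put $u_{ji}=u_{ij}$, and set
$$
q_{ij}=u_{ij}\quad(i\ne j),\qquad q_{jj}=u_{1j}u_{2j}\cdots u_{gj}.
$$
Let $A_q$ be Mumford's quotient of $\mathbb G_m^g$ by the periods $(q_{ij})$, regarded as an abelian variety over $\Omega$.

\begin{thmC}
Every smooth projective curve over $\Omega$ with a nonconstant map to $A_q$ has genus at least $2^{(g-1)/2}$. In characteristic $p>0$, its $p$-rank satisfies the same bound.
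\end{thmC}

The idea is to let the periods of $A_q$ degenerate at $g$ different rates, each infinitely faster than the next. A curve on $A_q$ then degenerates to a graph whose edges come in $g$ colors, and the edges of color at least $j$ form a number of connected clusters. A maximum principle forces growth as $j$ increases. Either a cluster breaks into several smaller clusters, or the smaller cluster inside it is attached to the rest of the graph at more points. Both alternatives create cycles, and on balance the count grows by a factor of $\sqrt2$ at each step.

The use of maximal degenerations to constrain cycles on abelian varieties is not new. It goes back to an idea of Kontsevich (see \cite{Zharkov}), and colored graphs carrying the monodromy pairing are central to \cite{EGFS,ES}, where they give congruences. Graphs whose edge lengths have several orders of magnitude appear in the work of Amini and Nicolussi (\cite{AN}). What we add is that, for such lengths, positivity alone forces the graph to be large.

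Our results fall short of an exponential bound for the covering \textit{gonality}. The argument counts the cycles of a graph, and a graph with many cycles can still have small gonality. We return to this in \S5.

\section{Background}

This section fixes notation and states the facts about degenerating abelian varieties that we use. The basic references are \cite[Exp.~IX]{SGA7} and \cite{FC}.

Graphs are finite and may have loops and multiple edges. We orient each edge $e$, from $e^-$ to $e^+$. A cycle $\gamma\in H_1(\Gamma,\ZZ)$ is then an integer function $e\mapsto\gamma(e)$ whose net flow out of every vertex is zero. We write $b_1(\Gamma)$ for the rank of $H_1(\Gamma,\ZZ)$.

Let $L$ be a totally ordered $\QQ$-vector space. A subspace $L'$ is \textit{convex} if $0\le a\le b$ and $b\in L'$ imply $a\in L'$. In that case $L/L'$ inherits a total order.

\begin{definition}\label{lex}
A symmetric $g\times g$ matrix $Q=(Q_{ab})$ with entries in $L$ is \textit{lexicographic} if there are convex subspaces
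$$
L_1\supset L_2\supset\cdots\supset L_{g+1}
$$
such that, for each $j$, the entries $Q_{1j},\dots,Q_{jj}$ lie in $L_j$ and are linearly independent modulo $L_{j+1}$.
\end{definition}

Note that the entries $Q_{ab}$ with $a\le b$ are then linearly independent.

\begin{example}\label{valuation}
List the variables of $R$ as $u_{11},u_{12},u_{22},u_{13},u_{23},u_{33},\dots$, and order $L=\QQ^{g(g+1)/2}$ lexicographically. Sending a nonzero power series to its least exponent vector defines a valuation $v$ on $\Frac(R)$. Fix an extension
$$
v\colon\Omega^*\to L.
$$
Let $L_j$ be the span of the $v(u_{ab})$ with $\max(a,b)\ge j$. This is a convex subspace. We have $v(q_{aj})=v(u_{aj})$ for $a<j$, and
$$
v(q_{jj})\equiv v(u_{1j})+\cdots+v(u_{jj})\pmod{L_{j+1}}.
$$
Hence $Q=(v(q_{ab}))$ is lexicographic.
\end{example}

For $0\ne\lambda\in\ZZ^g$, the element
$$
\prod_{a,b}q_{ab}^{\lambda_a\lambda_b}=\prod_j u_{jj}^{\lambda_j^2}\prod_{i<j}u_{ij}^{(\lambda_i+\lambda_j)^2}
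$$
lies in the maximal ideal of $R$. Mumford's construction (\cite{Mumford}, \cite[Ch.~III]{FC}) therefore gives a semiabelian scheme $\Gc$ over $R$ with periods $(q_{ab})$. Its closed fiber is $\mathbb G_m^g$, and its geometric generic fiber is the principally polarized abelian variety $A_q$.

Now let $D$ be a complete discrete valuation ring with algebraically closed residue field. If an abelian variety $A$ over $\Frac(D)$ has semiabelian reduction, let $X(A)$ be the character group of the maximal torus in the closed fiber. This is an additive contravariant functor of $A$.

\begin{theorem}[{\cite[Exp.~IX, \S\S10, 12]{SGA7}, \cite[Ch.~III, \S\S8, 10]{FC}}]\label{pairing}
If $A$ is principally polarized, then $X(A)$ carries a positive definite symmetric integral pairing $\langle\ ,\ \rangle_A$, the monodromy pairing, with the following properties.
\begin{enumerate}
\item Let $\alpha\colon J\to A$ be a homomorphism between two such abelian varieties, and let $\beta\colon A\to J$ be its dual. Then for $\gamma\in X(J)$ and $\chi\in X(A)$,
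$$
\langle\gamma,\alpha^*\chi\rangle_J=\langle\beta^*\gamma,\chi\rangle_A.
$$
\item Let $J$ be the Jacobian of the smooth generic fiber of a semistable curve over $D$. Let $\Gamma$ be the dual graph of the closed fiber, and let $xy=t_e$ be a local equation at the node $e$. Then $X(J)=H_1(\Gamma,\ZZ)$ and
$$
\langle\gamma,\gamma'\rangle_J=\sum_e\ord_D(t_e)\,\gamma(e)\gamma'(e).
$$
\item If $A$ is obtained from $\Gc$ through an injective local homomorphism $R\to D$, then $X(A)=\ZZ^g$ and the pairing has matrix $(\ord_D(q_{ab}))$.
\end{enumerate}
\end{theorem}

We also need the following extension results.

\begin{proposition}\label{extension}
Let $S$ be a normal noetherian domain.
\begin{enumerate}
\item If $\Cc$ is a semistable curve over $S$, then $\Pic^0_{\Cc/S}$ is a semiabelian scheme \textup{(\cite[\S9.4, Thm.~1]{BLR})}.
\item A homomorphism between the generic fibers of two semiabelian schemes over $S$ extends uniquely over $S$ \textup{(\cite[Ch.~I, Prop.~2.7]{FC})}.
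\end{enumerate}
\end{proposition}

\begin{remark}\label{prank}
In characteristic $p$, the $p$-rank of a semistable curve is the stable rank of Frobenius on $H^1(\Oc)$. It can only drop under specialization. It equals $b_1$ of the dual graph plus the sum of the $p$-ranks of the normalized components.
\end{remark}

\section{Graphs with lexicographic periods}

Fix a lexicographic matrix $Q$, with subspaces $L_j$ as in Definition \ref{lex}. In this section we prove the combinatorial statement behind Theorem C.

\begin{theorem}\label{graph}
Let $\Gamma$ be a graph with edge lengths $\ell_e\in L$, all positive. Suppose there are cycles $x_1,\dots,x_g\in H_1(\Gamma,\ZZ)$, not all zero, and homomorphisms $\phi_1,\dots,\phi_g\colon H_1(\Gamma,\ZZ)\to\ZZ$ such that
\begin{equation}\label{period}
\sum_e\ell_e\,\gamma(e)\,x_j(e)=\sum_{a=1}^g\phi_a(\gamma)\,Q_{aj}
\end{equation}
for every cycle $\gamma$ and every $j$. Then $b_1(\Gamma)\ge 2^{(g-1)/2}$.
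\end{theorem}

We keep these hypotheses for the rest of the section, and write $\langle\gamma,x_j\rangle$ for the left side of \eqref{period}.

\begin{definition}
The \textit{color} of an edge $e$ is the largest $j$ with $x_j(e)\ne0$, or $0$ if there is no such $j$. Let $1\le j\le g$.
\begin{enumerate}
\item $\Gamma_{<j}$ is the subgraph consisting of all vertices of $\Gamma$ and the edges of color less than $j$.
\item A \textit{$j$-cluster} is a connected component of the subgraph formed by the edges of color at least $j$ and their endpoints.
\item For $j<g$, the \textit{children} of a $j$-cluster are the $(j+1)$-clusters it contains.
\end{enumerate}
\end{definition}

We begin by relating the color of an edge to its length.

\begin{lemma}\label{triangular}
Let $e$ be an edge, $\gamma$ a cycle, and $1\le j\le g$.
\begin{enumerate}
\item If $e$ has color at least $j$, then $\ell_e\in L_j$.
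\item $\langle\gamma,x_j\rangle\in L_{j+1}$ if and only if $\phi_1(\gamma)=\cdots=\phi_j(\gamma)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $e$ has color $i\ge j$. The lengths are positive and $x_i(e)$ is a nonzero integer, so
$$
0<\ell_e\le\langle x_i,x_i\rangle=\sum_a\phi_a(x_i)Q_{ai}.
$$
The right side lies in $L_i\subset L_j$, and (1) follows by convexity. For (2), reduce \eqref{period} modulo $L_{j+1}$. The entries $Q_{aj}$ with $a>j$ become zero, and those with $a\le j$ remain independent.
\end{proof}

The next lemma shows that a cluster uses all the colors available to it. In particular, a $j$-cluster with $j<g$ has at least one child.

\begin{lemma}\label{colors}
Let $K$ be a $j$-cluster and let $j\le i\le g$. Then $K$ contains an edge $e$ of color $i$ with $\ell_e\notin L_{i+1}$. Moreover $b_1(K)\ge1$.
\end{lemma}

\begin{proof}
For $i\ge j$, the cycle $x_i$ is supported on edges of color at least $j$, so its restriction $y_i$ to $K$ is again a cycle. All lengths in $K$ lie in $L_j$. If $j>1$ this gives $\langle y_i,x_{j-1}\rangle\in L_j$, and hence $\phi_a(y_i)=0$ for $a<j$ by Lemma \ref{triangular}. Thus for $i,b\ge j$,
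$$
\sum_{e\in K}\ell_e\,x_i(e)\,x_b(e)=\sum_{a\ge j}\phi_a(y_i)\,Q_{ab}.
$$
The left side is symmetric in $i$ and $b$. Let $\Phi$ be the matrix with entries $\Phi_{ia}=\phi_a(y_i)$, for $i,a\ge j$. Since the $Q_{ab}$ with $a\le b$ are independent, $\Phi M$ is symmetric for every rational symmetric matrix $M$. Taking $M$ to be the identity shows that $\Phi$ is symmetric. Then $\Phi$ commutes with every symmetric matrix, so it is a scalar $m$. Therefore
$$
\sum_{e\in K}\ell_e\,x_i(e)^2=m\,Q_{ii}\qquad\text{for all }i\ge j.
$$
The left side is positive for some $i$, because $K$ has an edge. So $m\ne0$, and for every $i\ge j$ the sum lies outside $L_{i+1}$. Hence some edge $e$ of $K$ has $x_i(e)\ne0$ and $\ell_e\notin L_{i+1}$. By Lemma \ref{triangular}(1) its color is exactly $i$. Finally $y_i\neq 0$, so $b_1(K)\ge1$.
\end{proof}

A cycle $\gamma$ in $\Gamma_{<g}$ has $\langle\gamma,x_g\rangle=0$. By Lemma \ref{triangular}(2) all the $\phi_a(\gamma)$ vanish, so $\langle\gamma,x_j\rangle=0$ for every $j$. For $1\le j<g$ we can therefore choose a function $z_j$ on the vertices of $\Gamma$, with values in the ordered space $L_j/L_{j+1}$, such that
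\begin{equation}\label{potential}
z_j(e^+)-z_j(e^-)\equiv\ell_e\,x_j(e)\pmod{L_{j+1}}
\end{equation}
for every edge $e$ of $\Gamma_{<g}$. We also put $z_0=0$. The following number measures how widely a cluster is attached to the edges of lower color.

\begin{definition}
The \textit{spread} $n(K)$ of a $j$-cluster $K$ is the maximum, over the connected components $B$ of $\Gamma_{<j}$, of the number of values taken by $z_{j-1}$ on the vertices common to $K$ and $B$.
\end{definition}

Thus $n(K)\ge1$ always, and $n(K)=1$ for a $1$-cluster.

Now let $K$ be a $j$-cluster with $j<g$. By a \textit{piece} of $K$ we mean a connected component of the graph formed by the vertices of $K$ and its edges of color exactly $j$. A piece may be a single vertex. A vertex of a piece is a \textit{terminal} if it lies in a child of $K$. Every piece has a terminal, since $K$ is connected and has a child. Here is the maximum principle.

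\begin{lemma}\label{max}
On each piece $M$ of $K$, the function $z_j$ attains both its maximum and its minimum at terminals.
\end{lemma}

\begin{proof}
Let $U$ be the set of vertices of $M$ at which $z_j$ is largest, and suppose that $U$ contains no terminal. Then $U$ is not all of $M$, so some edge of $M$ joins $U$ to its complement. No edge of color greater than $j$ meets $U$. Hence every edge that meets $U$ and has $x_j(e)\ne0$ belongs to $M$.

Orient the edges of $M$ that leave $U$ away from $U$. Along each of them $z_j$ strictly decreases. As $\ell_e>0$, equation \eqref{potential} gives $x_j(e)<0$. So the net flow of $x_j$ out of $U$ is negative, which is impossible for a cycle. The minimum is treated in the same way.
\end{proof}

We can now compare the spread of a cluster with the spreads of its children.

\begin{lemma}\label{doubling}
Let $K$ be a $j$-cluster with $j<g$, and let $K_1,\dots,K_t$ be its children.
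\begin{enumerate}
\item If $t=1$, then $n(K_1)\ge2$.
\item In all cases,
$$
\sum_{s=1}^t\bigl(n(K_s)+1\bigr)\ \ge\ 2\,n(K).
$$
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{colors}, $z_j$ is nonconstant on some piece of $K$. By Lemma \ref{max} this piece has two terminals with different values of $z_j$. They lie in the same component of $\Gamma_{<j+1}$, and if $t=1$ they both lie in $K_1$. This proves (1).

For (2), put $n=n(K)$. The inequality is clear if $n=1$, so assume $n\ge2$, and hence $j\ge2$. Choose a component $B$ of $\Gamma_{<j}$ and vertices $v_1,\dots,v_n$ common to $K$ and $B$ at which $z_{j-1}$ takes distinct values. The function $z_j$ has a constant value $c$ on $B$. Let $M_i$ be the piece of $K$ containing $v_i$, and set
$$
T_i=\{(s,z_j(w))\mid 1\le s\le t,\ w\text{ a vertex of both }M_i\text{ and }K_s\}.
$$
Each $T_i$ is nonempty.

We claim that the sets $T_i$ are pairwise disjoint. Suppose that $w\in M_i$ and $w'\in M_{i'}$ lie in the same child $K_s$ and that $z_j(w)=z_j(w')$. Choose paths to form a closed walk
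$$
v_i\xrightarrow{\ M_i\ }w\xrightarrow{\ K_s\ }w'\xrightarrow{\ M_{i'}\ }v_{i'}\xrightarrow{\ B\ }v_i,
$$
and let $\gamma$ be its class. The edges of $B$ have $x_j(e)=0$, and the edges of $K_s$ have length in $L_{j+1}$. Therefore
$$
\langle\gamma,x_j\rangle\equiv(z_j(w)-c)+(c-z_j(w'))=0\pmod{L_{j+1}}.
$$
By Lemma \ref{triangular}(2), $\phi_1(\gamma)=\cdots=\phi_j(\gamma)=0$. The same lemma, applied with $j-1$, now gives $\langle\gamma,x_{j-1}\rangle\in L_j$. But the first three paths lie in $K$, where all lengths belong to $L_j$. Hence
$$
0\equiv\langle\gamma,x_{j-1}\rangle\equiv z_{j-1}(v_i)-z_{j-1}(v_{i'})\pmod{L_j}.
$$
So $i=i'$, which proves the claim.

If $T_i$ has only one element, then $z_j$ is constant on $M_i$ by Lemma \ref{max}, so $T_i=\{(s,c)\}$ for some $s$. By the claim this happens for at most $t$ values of $i$. It follows that the union of the $T_i$ has at least $2n-t$ elements. On the other hand, all the $M_i$ lie in the component of $\Gamma_{<j+1}$ that contains $B$. So at most $n(K_s)$ elements of the union have first coordinate $s$. Thus $\sum_s n(K_s)\ge2n-t$.
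\end{proof}

\begin{proof}[Proof of Theorem \ref{graph}]
Define an increasing function $\psi$ on the positive integers by
$$
\psi(1)=1,\qquad\psi(n)=\sqrt2+(2-\sqrt2)(n-2)\quad(n\ge2).
$$
Then $\psi(2)=\sqrt2$ and $\psi(3)=2$. Since $\sqrt2/3<2-\sqrt2<2/3$, we have
$$
\frac{\sqrt2}{3}(n+1)\le\psi(n)\le n\quad(n\ge1),\qquad\psi(n)\le\frac{2n}{3}\quad(n\ge3).
$$
We claim that, in the notation of Lemma \ref{doubling},
\begin{equation}\label{growth}
\sum_{s=1}^t\psi(n(K_s))\ \ge\ \sqrt2\,\psi(n(K)).
\end{equation}
Put $n=n(K)$. There are three cases.
\begin{itemize}
\item If $n\ge3$, then by Lemma \ref{doubling}(2) the left side is at least $\frac{\sqrt2}{3}\cdot2n\ge\sqrt2\,\psi(n)$.
\item If $n\le2$ and $t\ge2$, the left side is at least $2\ge\sqrt2\,\psi(n)$.
\item If $n\le2$ and $t=1$, then Lemma \ref{doubling} gives $n(K_1)\ge n+1$, and $\psi(n+1)=\sqrt2\,\psi(n)$.
\end{itemize}

There is at least one $1$-cluster, as the $x_j$ are not all zero. Every $(j+1)$-cluster is the child of exactly one $j$-cluster. Applying \eqref{growth} for $j=1,\dots,g-1$, we obtain
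$$
\sum_K n(K)\ \ge\ \sum_K\psi(n(K))\ \ge\ 2^{(g-1)/2},
$$
where the sums run over the $g$-clusters.

Finally, let $\Gamma'$ be obtained from $\Gamma$ by contracting each component of $\Gamma_{<g}$ to a point. Then $b_1(\Gamma')\le b_1(\Gamma)$. The image in $\Gamma'$ of a $g$-cluster $K$ is obtained from $K$ by identifying vertices, and at least $n(K)$ vertices are identified with one another. So this image has first Betti number at least
$$
b_1(K)+n(K)-1\ \ge\ n(K).
$$
The images of different $g$-clusters have no edge in common, so their cycles are independent in $H_1(\Gamma',\ZZ)$. Therefore $b_1(\Gamma)\ge\sum_Kn(K)\ge2^{(g-1)/2}$.
\end{proof}

\section{Curves on Mumford's abelian variety}

In this section we prove Theorem C. Let $C$ be a smooth projective curve of genus $h$ over $\Omega$ with a nonconstant map to $A_q$, and let $J$ be its Jacobian. We obtain a nonzero homomorphism and its dual,
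$$
\alpha\colon J\to A_q,\qquad\beta\colon A_q\to J.
$$
In particular $h\ge1$.

Let $V\subset\Omega$ be the ring of the valuation $v$ from Example \ref{valuation}. It dominates $R$, and it is strictly henselian because $\Omega$ is algebraically closed. Mark a point of $C$. As the stack $\overline{\mathcal M}_{h,1}$ is proper, $C$ extends to a semistable curve $\Cc$ over $V$. Let $\Gamma$ be the dual graph of its closed fiber. The relative singular scheme of $\Cc$ has the form
\begin{equation}\label{sing}
\coprod_e\Spec V/(t_e),
\end{equation}
where $e$ runs over the edges of $\Gamma$ and $xy=t_e$ is an \'etale local equation at the corresponding node. Each $t_e$ is a nonzero element of the maximal ideal. Put
$$
\ell_e=v(t_e)>0.
$$

We need the monodromy pairing for $v$, which is not a discrete valuation. The following proposition reduces it to the discrete case.

\begin{proposition}\label{tropical}
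There are cycles $x_1,\dots,x_g\in H_1(\Gamma,\ZZ)$, not all zero, and homomorphisms $\phi_1,\dots,\phi_g\colon H_1(\Gamma,\ZZ)\to\ZZ$ that satisfy \eqref{period} with $Q_{ab}=v(q_{ab})$.
\end{proposition}

\begin{proof}
Take a finitely generated $R$-subalgebra of $V$, normalize it, and localize at the center of $v$. Since $R$ is excellent, the result is a normal noetherian local domain, and $V$ is the filtered union of such rings. So we can choose one of them, say $S$, such that $\Cc$, the elements $t_e$, and the decomposition \eqref{sing} are defined over $S$, and $\alpha$ and $\beta$ are defined over $\Frac(S)$. The geometric closed fiber of the curve over $S$ has dual graph $\Gamma$.

By Proposition \ref{extension}, $\alpha$ and $\beta$ extend to homomorphisms between $\Pic^0_{\Cc/S}$ and $\Gc_S$. On the character groups of the geometric closed fibers they induce
$$
\alpha^*\colon\ZZ^g\to H_1(\Gamma,\ZZ),\qquad\beta^*\colon H_1(\Gamma,\ZZ)\to\ZZ^g.
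$$
Let $x_j$ be the image of the $j$th basis vector under $\alpha^*$, and write $\beta^*=(\phi_1,\dots,\phi_g)$.

Consider an injective local homomorphism $S\to D$, where $D$ is a complete discrete valuation ring with algebraically closed residue field. Every noetherian local domain admits such a homomorphism. The closed fibers over $D$ are base changes of those over $S$, so the graph $\Gamma$ and the maps $\alpha^*$ and $\beta^*$ do not depend on $D$. For a cycle $\gamma$ and an index $j$, set
$$
f=\prod_e t_e^{\gamma(e)x_j(e)}\cdot\prod_a q_{aj}^{-\phi_a(\gamma)}\ \in\ \Frac(S)^*.
$$
The three parts of Theorem \ref{pairing} together say that $\ord_D(f)=0$ for every such $D$.

Equation \eqref{period} is the statement that $v(f)=0$. Suppose it fails. After replacing $f$ by $f^{-1}$ if necessary, we have $v(f)>0$. The localization of $S[f]\subset V$ at the center of $v$ is then a noetherian local domain which dominates $S$ and has $f$ in its maximal ideal. Choosing $D$ to dominate this ring gives $\ord_D(f)>0$, a contradiction.

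It remains to see that $\alpha^*\ne0$. Work over the fraction field of any one $D$ as above, and let $A'\ne0$ be the image of $\alpha$. Up to isogeny, $A'$ is a direct factor of both $J$ and $A_q$. Hence
$$
X(A_q)\otimes\QQ\to X(A')\otimes\QQ
$$
is surjective and $X(A')\to X(J)$ is injective. Since $A_q$ has purely toric reduction, so does $A'$. Thus $X(A')\ne0$, and $\alpha^*\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem C]
The matrix $(v(q_{ab}))$ is lexicographic by Example \ref{valuation}. By Proposition \ref{tropical} and Theorem \ref{graph},
$$
h\ \ge\ b_1(\Gamma)\ \ge\ 2^{(g-1)/2}.
$$
In characteristic $p$, Remark \ref{prank} shows that the $p$-rank of $C$ is also at least $b_1(\Gamma)$.
\end{proof}

\section{Curves on generic abelian varieties}

We now deduce Theorems A and B by specializing a generic abelian variety to $A_q$.

\begin{proof}[Proof of Theorem A]
Let $k$ be the algebraic closure of the prime field, and form $A_q$ over the corresponding field $\Omega$. Fix an integer $m\ge3$ invertible in $k$. Let $\mathcal M$ be the fine moduli space over $k$ of principally polarized abelian varieties of dimension $g$ with symplectic level $m$ structure. It is irreducible (\cite[Ch.~IV]{FC}).

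Let $C\to A$ be nonconstant, with $C$ of genus $h$, and choose a level structure on $A$. Spreading out gives a variety $B$ over $k$, a morphism $B\to\mathcal M$, and a family of smooth genus $h$ curves over $B$ with fiberwise nonconstant maps to the universal abelian variety. The morphism $B\to\mathcal M$ is dominant because $A$ is generic. In characteristic $p$, every curve in the family has $p$-rank at most that of $C$.

Extend scalars to $\Omega$, and embed $B_\Omega$ as a dense open subset of a variety $\overline B$ that is proper over $\mathcal M_\Omega$. Then $\overline B\to\mathcal M_\Omega$ is surjective. Choose a point $b\in\overline B(\Omega)$ at which the abelian variety is $A_q$, and a smooth curve $T\to\overline B$ whose image meets $B_\Omega$, with a point $0\in T$ mapping to $b$.

After a finite base change and after shrinking $T$ around $0$, the family of curves has a regular semistable model over $T$. A rational map over $T$ from a regular scheme to an abelian scheme is a morphism, so the map to the universal abelian variety extends to this model. The degree of the pullback of a relatively ample line bundle is positive and constant in the family. Therefore some component of the fiber over $0$ maps nonconstantly to $A_q$.

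The normalization of this component has genus at most $h$. In characteristic $p$, its $p$-rank is at most that of $C$, by Remark \ref{prank}. Both bounds now follow from Theorem C.
\end{proof}

\begin{proof}[Proof of Theorem B]
Let $d=\deg(X)$. A general one-dimensional linear section of $X$ is an irreducible curve of degree $d$, and two general points of $X$ lie on such a section. So the rational map to $A$ is defined and nonconstant on an open subset of a general section. It extends to the normalization of that curve, whose genus is at most $(d-1)(d-2)/2$. Theorem A gives
$$
\frac{d^2}{2}>\frac{(d-1)(d-2)}{2}\ge2^{(g-1)/2},
$$
that is, $d>2^{(g+1)/4}$. For the last assertion, apply this to the image of $C$ under the embedding of $A$ by $|3\Theta|$.
\end{proof}

\section{Open problems}

We end with three problems that our argument does not settle.

The first concerns gonality. The clusters produced in \S2 may be strung out along the graph, so that few of them are separated by any one small set of edges. Counting them therefore gives no bound on the degree of a map to a tree.

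\begin{question}
Does the covering gonality of a generic abelian variety of dimension $g$ grow exponentially with $g$?
\end{question}

The second concerns the gap between Theorem A and the curves that one can construct, whose genus is of factorial size.

\begin{problem}
Determine the order of growth of $\log\covgen(A)$ for generic $A$. It lies between constant multiples of $g$ and $g\log g$.
\end{problem}

Finally, a lexicographic matrix needs a valuation of rational rank at least $g(g+1)/2$, so our examples live over large fields. Over $\overline\QQ$, Tsimerman (\cite{Tsimerman}) proved that for $g\ge4$ there are abelian varieties of dimension $g$ which are not quotients of any Jacobian of dimension at most $2g-1$.

\begin{question}
Is there a constant $c>1$ such that, for all large $g$, some abelian variety of dimension $g$ over $\overline\QQ$, or over $\overline{\FF_p(t)}$, contains no curve of geometric genus less than $c^g$?
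\end{question}

\begin{thebibliography}{BDELU17}

\bibitem[Alv26]{Alvarado}
N.~Alvarado, \emph{Seshadri constants and the degree of curves in abelian varieties}, arXiv:2606.09418.

\bibitem[AN20]{AN}
O.~Amini and N.~Nicolussi, \emph{Moduli of hybrid curves I: variations of canonical measures}, arXiv:2007.07130.

\bibitem[BCV95]{BCV}
F.~Bardelli, C.~Ciliberto, and A.~Verra, \emph{Curves of minimal genus on a general abelian variety}, Compositio Math. \textbf{96} (1995), 115--147.

\bibitem[BDELU17]{BDELU}
F.~Bastianelli, P.~De~Poi, L.~Ein, R.~Lazarsfeld, and B.~Ullery, \emph{Measures of irrationality for hypersurfaces of large degree}, Compos. Math. \textbf{153} (2017), 2368--2393.

\bibitem[BLR90]{BLR}
S.~Bosch, W.~L\"utkebohmert, and M.~Raynaud, \emph{N\'eron models}, Springer, 1990.

\bibitem[EGFS25]{EGFS}
P.~Engel, O.~de~Gaay~Fortman, and S.~Schreieder, \emph{Matroids and the integral Hodge conjecture for abelian varieties}, arXiv:2507.15704.

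\bibitem[ES26]{ES}
P.~Engel and S.~Schreieder, \emph{On the degree of subvarieties on abelian varieties}, arXiv:2606.31894.

\bibitem[FC90]{FC}
G.~Faltings and C.-L.~Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem[Mar20]{Martin}
O.~Martin, \emph{On a conjecture of Voisin on the gonality of very general abelian varieties}, Adv. Math. \textbf{369} (2020), 107173.

\bibitem[Mum72]{Mumford}
D.~Mumford, \emph{An analytic construction of degenerating abelian varieties over complete rings}, Compositio Math. \textbf{24} (1972), 239--272.

\bibitem[Pir95]{Pirola}
G.~P.~Pirola, \emph{Abel--Jacobi invariant and curves on generic abelian varieties}, Abelian varieties (Egloffstein, 1993), de Gruyter, 1995, 237--249.

\bibitem[SGA7]{SGA7}
A.~Grothendieck, \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique (SGA 7 I)}, Lecture Notes in Math., vol.~288, Springer, 1972.

\bibitem[SU20]{SU}
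D.~Stapleton and B.~Ullery, \emph{The degree of irrationality of hypersurfaces in various Fano varieties}, Manuscripta Math. \textbf{161} (2020), 377--408.

\bibitem[Tsi23]{Tsimerman}
J.~Tsimerman, \emph{Abelian varieties are not quotients of low-dimension Jacobians}, arXiv:2302.05860.

\bibitem[Voi18]{Voisin}
C.~Voisin, \emph{Chow ring and gonality of general abelian varieties}, Ann. H. Lebesgue \textbf{1} (2018), 313--332.

\end{thebibliography}

\end{document}
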